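\documentclass[11pt, reqno]{amsart}

\usepackage{amsfonts,amsmath,amsthm,amssymb}
\usepackage[shortlabels]{enumitem}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defn}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Failure of strong comparison and unique continuation]
{Failure of strong comparison and unique continuation for $p$-harmonic functions in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the strong comparison principle and the unique continuation property both fail for the horizontal $p$-Laplacian of the Carnot group $\mathbb H^1\times\R$, for every $1<p<\infty$ with $p\ne2$. For $p=2$ both properties hold. The examples lift to many other Carnot groups, including all non-abelian groups of rank three. We also show that for $p\ne 2$ the strong comparison principle fails in $\R^n$, $n\ge3$, for the $p$-Laplacian of a measurable Riemannian metric comparable to the Euclidean one.
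\end{abstract}

\maketitle

\section{Introduction}

In a region of the Euclidean plane, the solutions of the $p$-Laplace equation
$$\dv(|\nabla u|^{p-2}\nabla u)=0,\qquad 1<p<\infty,$$
share two basic properties with harmonic functions (see Manfredi \cite{Man88}).

\smallskip
(SC) {\em Strong comparison principle.} If $u\le v$ are solutions that agree at one point, then $u\equiv v$.

\smallskip
(UC) {\em Unique continuation.} If a solution $u$ vanishes on a non-empty open set, then $u\equiv0$.

\smallskip
\noindent
Whether these properties persist in $\R^n$ for $n\ge3$ and $p\neq2$ is a long-standing problem; see \cite{GM14, Lin19}. Tolksdorf \cite{Tol83} proved (SC) when one of the two solutions has no critical points, which is enough for the work of Kichenassamy and V\'eron \cite{KV86} on the Euclidean Green function. Capogna and Zhou \cite{CZ18} extended Tolksdorf's theorem to H\"ormander vector fields, again under a non-vanishing assumption on the gradient.

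Such an assumption is a real restriction outside $\R^n$. Already in the Heisenberg group, the horizontal gradient of the Green function vanishes along the center. Accordingly, the uniqueness theorems for Green functions of Bonk, Capogna and Zhou \cite{BCZ} in Ahlfors $Q$-regular spaces with a $Q$-Poincar\'e inequality, and of Garofalo \cite{Gar26} in Carnot groups, are proved without (SC). In \cite{BCZ} it is shown that two Green functions for the Cheeger $Q$-Laplacian that have the same pole and agree at one point are identical. One would like to know whether ordered $p$-harmonic functions in these spaces always behave in this way. For $p=2$ they do, by linearity and the Harnack inequality.

We show here that for every other value of $p$ they do not, even for a left-invariant operator on a group of step two. Let $\G=\mathbb H^1\times\R$ be the product of the first Heisenberg group and a line. We realize it as $\R^4$ with the product
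$$(x,y,z,s)(x',y',z',s')=(x+x',\,y+y',\,z+z'+xy',\,s+s')$$
and the orthonormal left-invariant horizontal frame
\begin{equation}\label{fields}
X_1=\partial_x,\qquad X_2=\partial_y+x\partial_z,\qquad X_3=\partial_s .
\end{equation}
We write $Xu=(X_1u,X_2u,X_3u)$. A function is {\em $p$-harmonic} if it is a continuous weak solution of
\begin{equation}\label{plap}
\sum_{i=1}^3X_i\big(|Xu|^{p-2}X_iu\big)=0 .
\end{equation}
The group $\G$ is Ahlfors $5$-regular and supports a $1$-Poincar\'e inequality, and \eqref{plap} is its Cheeger $p$-Laplace equation. Our main result is the following.

\begin{thm}\label{main}
Let $1<p<\infty$, $p\ne2$, and let $\Om=\{|x|<1,\ |s|<1\}\subset\G$. There exist bounded $p$-harmonic functions $u,v$ on $\Om$ with the following properties:
\begin{enumerate}[label=\text{(\roman*)},font=\normalfont,leftmargin=*]
\item $u\le v$ on $\Om$, and $u\not\equiv v$.
\item $u=v=0$ on $\Om\cap\{x\le0\}$.
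\item $u$ is non-constant in every neighborhood of every point of $\Om\cap\{x=0\}$.
\end{enumerate}
In particular, both {\rm (SC)} and {\rm (UC)} fail on $\G$.
\end{thm}

For $p=2$ both properties hold on every Carnot group, by theorems of Bony \cite{Bon69}. Theorem \ref{main} is therefore a purely non-linear effect. It covers the conformal exponent $p=Q=5$. It is not caused by a lack of regularity, since $Xu$ and $Xv$ are locally H\"older continuous \cite{CM22}. To our knowledge, this is the first counterexample to (SC), and for $p\neq 2$ the first to (UC), for the $p$-Laplacian of a Carnot group. It shows that the assumption on the gradient in \cite{CZ18} cannot be dropped.

\begin{rem}
The examples are stable: every sufficiently small Lipschitz change of the boundary values of $u$ in $\{x>1/2\}$, periodic in $y$ and $z$, gives a solution that still vanishes for $x\le0$ (Theorem \ref{shield}). One can also arrange that the two solutions are non-constant on the set where they agree. Indeed, $\bar u(x,y,z,s)=u(-x,-y,z,s)$ is $p$-harmonic and vanishes for $x\ge0$, so $u+\bar u$ and $v+\bar u$ are $p$-harmonic as well.
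\end{rem}

The examples pass to all groups that have $\G$ as a quotient.

\begin{cor}\label{groups}
Let $G$ be a Carnot group with Lie algebra $\mathfrak g_1\oplus\mathfrak g_2\oplus\cdots$ and an arbitrary inner product on $\mathfrak g_1$. Suppose that $\dim\mathfrak g_1\ge3$, and that the form $\mu([\cdot,\cdot])$ on $\mathfrak g_1$ has rank two for some $\mu\in\mathfrak g_2^*$. If $1<p<\infty$ and $p\ne2$, then {\rm (SC)} and {\rm (UC)} fail in every bounded region of $G$.
\end{cor}

The hypothesis holds for all non-abelian Carnot groups of rank three and all non-abelian free Carnot groups of rank at least three. It also holds for the groups of unipotent upper triangular matrices of size at least four, and for the product of $\mathbb H^1$ with any non-trivial Carnot group.

The Cheeger $p$-Laplacian depends on a choice of measurable inner product on the cotangent bundle. With this freedom, (SC) fails in Euclidean space too.

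\begin{thm}\label{euclid}
Let $n\ge3$ and $1<p<\infty$, $p\ne2$. There exists a measurable, symmetric, bounded and uniformly elliptic matrix field $A$ on $\R^n$, with $\det A=1$, such that {\rm (SC)} fails for
\begin{equation}\label{Aeq}
\dv\big((A\nabla u\cdot\nabla u)^{(p-2)/2}A\nabla u\big)=0 .
\end{equation}
More precisely, in some region there are bounded solutions $u\le v$, $u\not\equiv v$, that agree on a non-empty open set.
\end{thm}

For $p=2$, (SC) holds for every such $A$. We know of no earlier counterexample to (SC) for equations of the form \eqref{Aeq}.

\begin{rem}
Our construction does not apply to the standard $p$-Laplacian of $\R^n$ or of the Heisenberg groups. Those cases are left open.
\end{rem}

Both theorems come from one mechanism. The difference of two solutions satisfies a linear equation with conductivity comparable to $(|Xu|+|Xv|)^{p-2}$. We place a sequence of thin layers in front of the hyperplane $\{x=0\}$, in which $|Xu|$ is alternately very small and extremely small. For $p\ne2$, each pair of layers consists of a good conductor and a poor one, and the good conductor drains any perturbation to the boundary $\{|s|=1\}$. A perturbation that enters the pair with energy $E$ leaves it with energy about $E^{1+\kappa}$, where $\kappa=|1/p-1/2|$. After infinitely many pairs, nothing is left.

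Several ingredients have linear ancestors. Superposing high-frequency waves in thin layers is the classical way to disprove unique continuation for rough coefficients, due to Pli\'s \cite{Pli63} and Miller \cite{Mil74}. See Martio \cite{Mar88} for non-linear equations with rough coefficients, and Bahouri \cite{Bah86} for sub-Laplacians perturbed by a smooth potential. The waves in Section 4 are non-linear analogs of the harmonic function $e^{s-x^2/2}\sin z$, which underlies the Baouendi--Goulaouic example \cite{BG72}. The cascade in Section 5 is of Pli\'s--Miller type. Superlinear energy inequalities are a standard tool in the study of dead cores \cite{ADS02}. What is new here is that the superlinear gain is produced by the waves themselves, in an equation with no lower-order term.

Section 2 collects the known facts that we use. Section 3 shows that a suitable sequence of solutions acts as a shield. Section 4 constructs such a sequence on $\G$ and proves Theorem \ref{main} and Corollary \ref{groups}. Theorem \ref{euclid} is proved in Section 5.

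\section{Preliminaries}

We treat two settings at the same time.

\smallskip
(C) The space is $\R^4$ with coordinates $(x,y,z,s)$, $X$ is given by \eqref{fields}, and $A=I$.

\smallskip
(E) The space is $\R^3$ with coordinates $(x,y,s)$, and $X=\nabla$. The matrix field $A$ is measurable, symmetric, bounded, uniformly elliptic, and $2\pi$-periodic in $y$.

\smallskip\noindent
We put $\A(\xi)=(A\xi\cdot\xi)^{(p-2)/2}A\xi$, suppressing the dependence on the point. For $\xi,\zeta\in\R^3$ with $\zeta\neq0$ we have the standard inequalities
\begin{equation}\label{struct}
\begin{aligned}
|\A(\xi+\zeta)-\A(\xi)|&\le C(|\xi|+|\zeta|)^{p-2}|\zeta|,\\
(\A(\xi+\zeta)-\A(\xi))\cdot\zeta&\ge c\,(|\xi|+|\zeta|)^{p-2}|\zeta|^2 ,
\end{aligned}
\end{equation}
where $c,C>0$ depend only on $p$ and the ellipticity bounds of $A$. All integrals are taken with respect to Lebesgue measure.

\subsection{Weak solutions}

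For an open set $U$, let $W^{1,p}(U)$ be the space of functions $f\in L^p(U)$ with $Xf\in L^p(U)$, and let $W^{1,p}_0(U)$ be the closure of $C_0^\infty(U)$ in it. The usual product and truncation rules hold, and compactly supported elements of $W^{1,p}(U)$ belong to $W_0^{1,p}(U)$; see \cite{GN96}. It follows that
\begin{equation}\label{lattice}
f\in W^{1,p}(U),\quad 0\le f\le g,\quad g\in W^{1,p}_0(U)\quad\Longrightarrow\quad f\in W^{1,p}_0(U).
\end{equation}

A function $u\in W^{1,p}_{\rm loc}(U)$ is a {\em solution} if $\int\A(Xu)\cdot X\psi=0$ for all $\psi\in C_0^\infty(U)$. It is a {\em supersolution} (a {\em subsolution}) if the integral is non-negative (non-positive) whenever $\psi\ge0$. Solutions have continuous representatives \cite{Ser64, CDG93}, which we always use.

Suppose that $\|f\|_{L^p}\le C\|Xf\|_{L^p}$ for all $f\in W_0^{1,p}(U)$. Then for each $\Psi\in W^{1,p}(U)$, minimizing the energy gives a unique solution $u$ with $u-\Psi\in W^{1,p}_0(U)$. Testing with $(u-v)_+$ and using \eqref{struct} gives the following statement for such sets $U$.

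\begin{lem}[Weak comparison]\label{comp}
Let $u\in W^{1,p}(U)$ be a subsolution and $v\in W^{1,p}(U)$ a supersolution. If $(u-v)_+\in W_0^{1,p}(U)$, then $u\le v$ almost everywhere.
\end{lem}

These facts apply equally to the fields $(\partial_x,x\partial_z,\partial_s)$ on $\R^3$. Solutions for these fields are exactly the $p$-harmonic functions on $\G$ that do not depend on $y$. Away from $\{x=0\}$ the fields are linearly independent, so non-negative solutions there satisfy the classical Harnack inequality \cite{Ser64}. We also need the following case of the estimates of DiBenedetto \cite{DiB83} and Tolksdorf \cite{Tol84}.

\begin{prop}\label{C1a}
Let $|\beta|\le1$, and let $u$ be a bounded solution in $(-\frac12,\frac12)^3$ for the fields $(\partial_x,(1+\beta x)\partial_z,\partial_s)$, with $A=I$. Then
$$\|u\|_{C^{1,\alpha}([-\frac14,\frac14]^3)}\le C\sup|u|,$$
where $\alpha\in(0,1)$ and $C$ depend only on $p$.
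\end{prop}

\subsection{Poincar\'e and Sobolev inequalities}

Let $M$ be the quotient of $\{|x|<1,\ |s|<1\}$ obtained by reducing modulo $2\pi$ the remaining coordinates: $y,z$ in case (C), and $y$ in case (E). The fields $X$ descend to $M$. Solutions on $M$ lift to periodic solutions, as one sees by periodizing test functions.

A {\em layer} is a subset of $M$ defined by a condition on $x$ alone. Integration in $s$ shows that for every measurable layer $P$ and every $1\le\gamma\le p$,
\begin{equation}\label{poinc}
\|f\|_{L^\gamma(P)}\le2\|\partial_sf\|_{L^\gamma(P)}\le 2\|Xf\|_{L^\gamma(P)},\qquad f\in W^{1,p}_0(M).
\end{equation}
We fix the exponents
$$q=\min\{p,2\},\qquad r=\max\{p,2\},\qquad \kappa=\frac1q-\frac1r=\Big|\frac1p-\frac12\Big| .$$
Then
\begin{equation}\label{sob}
\|f\|_{L^{5q/(5-q)}(M)}\le C\|Xf\|_{L^q(M)},\qquad f\in W_0^{1,p}(M).
\end{equation}
To see this, multiply the lift of $f$ by a cutoff function in the periodic variables. Then apply the Sobolev inequality of $\G$ \cite{Fol75} or of $\R^3$, followed by \eqref{poinc}.

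\section{Shields}

In this section $p\ne2$, and we are in either setting (C) or (E). For integers $j\ge3$ put
$$x_j=\frac1j,\qquad h_j=\frac1{12j^2}.$$
The layers $\{|x-x_j|<3h_j\}$ are pairwise disjoint and lie in $\{0<x<1/2\}$. Inside the $j$th of them we distinguish a {\em ridge}, a cutoff zone, and two {\em valleys}:
\begin{gather*}
R_j=\{j^{-6}<x-x_j<2j^{-6}\},\qquad Z_j=\{h_j\le|x-x_j|\le2h_j\},\\
V_j^\pm=\{2h_j<\pm(x-x_j)<3h_j\}.
\end{gather*}
Let $\chi_j=\chi_j(x)$ equal $1$ for $|x-x_j|\le h_j$, vanish for $|x-x_j|\ge2h_j$, and be linear in between. Note that $\chi_j=1$ on $R_j$.

\begin{defn}\label{defshield}
A sequence of solutions $B_j\in W^{1,p}(M)$, defined for all large $j$, is called a {\em shield} if there are constants $c_0,C_0>0$ such that:
\begin{enumerate}[label=(\roman*), font=\upshape]
\item $\|B_j\|_{L^\infty(M)}+\|XB_j\|_{L^p(M)}\le j^{-4}$.
\item $e^{-C_0j^6}\le|XB_j|\le1$ almost everywhere on $R_j$.
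\item $|B_j|+|XB_j|\le e^{-c_0j^8}$ almost everywhere on $Z_j$.
\end{enumerate}
\end{defn}

By (i), the series $\Phi=\sum_{j\ge j_0}\chi_jB_j$ converges in $W^{1,p}(M)$ for every large $j_0$.

\begin{thm}\label{shield}
Let $(B_j)$ be a shield. If $j_0$ is large enough and $\delta=e^{-j_0^8}$, then the following holds. Let $f$ be a Lipschitz function on $M$ with $f=0$ for $x\le1/2$ and $|f|+|Xf|\le\delta$. Let $u_f$ be the solution with $u_f-\Phi-f\in W^{1,p}_0(M)$. Then:
\begin{enumerate}[label=\text{(\roman*)},font=\normalfont,leftmargin=*]
\item $|u_f|\le1/2$ on $M$, and $u_f=0$ on $\{x\le0\}$.
\item $u_f$ is non-constant in every neighborhood of every point of $\{x=0\}$.
\end{enumerate}
\end{thm}

The rest of the section is devoted to the proof. The constants $c,C>0$ may depend on $p$, the ellipticity bounds, $c_0$ and $C_0$, but not on $j$, $j_0$ or $f$. The letter $\Lambda$ stands for a quantity of the form $e^{Cj^6}$, which may change from line to line.

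\subsection{The relative energy}

Write $u=u_f$, and set
$$\Psi=\Phi+f,\qquad w=u-\Psi,\qquad H=\A(Xu)-\A(X\Psi),\qquad D=H\cdot Xw\ge0 .$$
Since $|\Psi|\le1/2$, Lemma \ref{comp} and \eqref{lattice} give $|u|\le1/2$. Hence $|w|\le1$. We will estimate the energies
$$E_j=\int_{\{x<x_j+3h_j\}}D,\qquad j\ge j_0 .$$

Put $\eta_i=e^{-c_0i^8/2}$ for $i\ge j_0$. Also put $Z_0=\{x\ge1/2\}$ and $\eta_0=\delta$, and let $\mathcal I=\{0\}\cup\{i: i\ge j_0\}$. We take $j_0$ so large that for $i\ge j_0$,
\begin{equation}\label{eta}
|X(\chi_iB_i)|\le\eta_i\quad\text{and}\quad(1+h_i^{-1})|XB_i|^{p-1}\le\eta_i^{p-1}\quad\text{on }Z_i .
\end{equation}
The first lemma says that $\Psi$ is a solution up to a tiny error.

\begin{lem}\label{error}
There is a constant $C_1$ such that for all $\psi\in W_0^{1,p}(M)$,
\begin{equation}\label{err1}
\Big|\int_M H\cdot X\psi\Big|\le C_1\sum_{i\in\mathcal I}\eta_i^{p-1}\int_{Z_i}|X\psi| .
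\end{equation}
Moreover, for $i\in\mathcal I$,
\begin{equation}\label{err2}
C_1\eta_i^{p-1}|Xw|\le\tfrac12D+C\eta_i^p\quad\text{almost everywhere on }Z_i.
\end{equation}
\end{lem}

\begin{proof}
Since $u$ is a solution, $\int H\cdot X\psi=-\int\A(X\Psi)\cdot X\psi$. The functions $f$ and $\chi_iB_i$ have disjoint supports, so we can estimate their contributions separately. The contribution of $f$ is bounded by the term $i=0$ in \eqref{err1}. Since $B_i$ is a solution,
$$\int\A(X(\chi_iB_i))\cdot X\psi=\int\big[\A(X(\chi_iB_i))\cdot X\psi-\A(XB_i)\cdot X(\chi_i\psi)\big].$$
The last integrand vanishes outside $Z_i$. On $Z_i$ it is bounded by $C\eta_i^{p-1}(|X\psi|+|\psi|)$, by \eqref{eta}. Now \eqref{err1} follows from \eqref{poinc} with $\gamma=1$.

On $Z_i$ we have $|X\Psi|\le\eta_i$. Let $K\ge1$. Where $|Xw|\ge K\eta_i$, \eqref{struct} gives
$$D\ge c|Xw|^p\ge cK^{p-1}\eta_i^{p-1}|Xw|.$$
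Elsewhere $\eta_i^{p-1}|Xw|\le K\eta_i^p$. Taking $K$ large, we obtain \eqref{err2}.
\end{proof}

\subsection{Superlinear decay}

Fix $j\ge j_0$. We choose a good conductor $P$ and a poor conductor $P'$ as follows:
$$(P,P')=(R_j,V_j^-)\ \text{ if }p>2,\qquad (P,P')=(V_j^+,R_j)\ \text{ if }p<2 .$$
In both cases $x$ is smaller on $P'$ than on $P$. Both layers have width at least $j^{-6}$, and neither meets any $Z_i$.

\begin{lem}\label{layers}
Almost everywhere we have
\begin{gather}
|Xw|^q\le\Lambda D\quad\text{and}\quad|H|\le C\big(D^{1-1/q}+D^{1-1/p}\big)\quad\text{on }P,\label{good}\\
|H|\le\Lambda D^{1-1/r}\quad\text{on }P'.\label{poor}
\end{gather}
\end{lem}

\begin{proof}
In a valley $\Psi=0$, so $|Xw|^p\le CD$ and $|H|\le CD^{1-1/p}$. This proves \eqref{good} for $p<2$ and \eqref{poor} for $p>2$.

On the ridge put $a=|X\Psi|=|XB_j|$ and $t=|Xw|$. Then $\Lambda^{-1}\le a\le1$. By \eqref{struct},
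$$D\ge c(a+t)^{p-2}t^2\qquad\text{and}\qquad|H|^2\le C(a+t)^{p-2}D .$$
If $p<2$, then $(a+t)^{p-2}\le\Lambda$, and \eqref{poor} follows. If $p>2$, then $t^2\le\Lambda D$. In this case $|H|\le CD^{1/2}$ where $t\le a$, while $|H|\le Ct^{p-1}\le CD^{1-1/p}$ where $t>a$. This proves \eqref{good}.
\end{proof}

Next we bound $w$ in the good conductor by De Giorgi's iteration.

\begin{lem}\label{sup}
If $E_j>0$, then $|w|\le\Lambda E_j^{1/q}$ almost everywhere on the middle third of $P$.
\end{lem}

\begin{proof}
For $k\ge0$ let $w_k=(w-k)_+$. Let $\zeta=\zeta(x)$ satisfy $0\le\zeta\le1$ and $|\zeta'|\le L$, where $L\ge1$, and suppose that $\zeta$ vanishes outside a layer $P^*\subset P$. By \eqref{err1} we have $\int H\cdot X(\zeta^pw_k)=0$. Using \eqref{good} and $q\le p$, we get
$$\int_{\{w>k\}}\zeta^pD\le pL\int_{P^*}\zeta^{p-1}|H|w_k\le CL\sum_{\gamma\in\{p,q\}}\int_{P^*}(\zeta^pD)^{1-1/\gamma}w_k .$$
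Since $w_k\le1$, Young's inequality shows that the left-hand side is at most $CL^p\int_{P^*}w_k^q$. Using \eqref{good} once more, we obtain
\begin{equation}\label{cacc}
\int_M|X(\zeta^{p/q}w_k)|^q\le\Lambda L^p\int_{P^*}w_k^q .
\end{equation}

Let $3d\ge j^{-6}$ be the width of $P$. For $m\ge0$ let $P_m$ be the layer obtained by widening the middle third of $P$ by $2^{-m}d$ on each side, so that $P_0=P$. For $\sigma>0$ put
$$k_m=\sigma(1-2^{-m}),\qquad y_m=\sigma^{-q}\int_{P_m}w_{k_m}^q .$$
Then $|P_m\cap\{w>k_{m+1}\}|\le2^{q(m+1)}y_m$. We apply \eqref{cacc} with $k=k_{m+1}$, $P^*=P_m$, $\zeta=1$ on $P_{m+1}$, and $L=2^{m+1}/d$. H\"older's inequality and \eqref{sob} give
$$y_{m+1}\le\Lambda\, b^m y_m^{1+q/5},\qquad b=2^{p+q^2/5}.$$
If $y_0\le\Lambda^{-5/q}b^{-25/q^2}$, then by induction $y_m\le b^{-5m/q}y_0\to0$. In that case $w\le\sigma$ on the middle third of $P$. By \eqref{poinc} and \eqref{good},
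$$\sigma^qy_0\le2^q\int_P|Xw|^q\le\Lambda E_j .$$
So the condition on $y_0$ holds for some $\sigma\le\Lambda E_j^{1/q}$. The same argument applies to $-w$.
\end{proof}

We now cut off $w$ in the poor conductor.

\begin{lem}\label{decay}
For all $j\ge j_0$ we have $E_{j+1}\le e^{Cj^6}E_j^{1+\kappa}+Ce^{-cj^8}$.
\end{lem}

\begin{proof}
Since $E_{j+1}\le E_j$, we may assume that $E_j>0$. Let $\sigma=\Lambda E_j^{1/q}$ be the bound from Lemma \ref{sup}, and let $Tw=\max\{-\sigma,\min\{w,\sigma\}\}$. Let $\zeta_1$ and $\zeta_2$ be functions of $x$ that decrease linearly from $1$ to $0$ across the middle third of $P$ and across $P'$, respectively, and are locally constant elsewhere. Consider
$$\psi=\zeta_1(w-Tw)+\zeta_2\,Tw\in W_0^{1,p}(M).$$
By Lemma \ref{sup}, $(w-Tw)X\zeta_1=0$ almost everywhere. Therefore
$$X\psi=\theta Xw+Tw\,X\zeta_2,\qquad\theta=\zeta_1\mathbf 1_{\{|w|>\sigma\}}+\zeta_2\mathbf 1_{\{|w|\le\sigma\}} .$$
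Here $0\le\theta\le1$. Moreover, $\theta=1$ for $x<x_j-3h_j$ and $\theta=0$ for $x>x_j+3h_j$. On every $Z_i$ we have $X\psi=\theta Xw$, and this vanishes unless $i\ge j$. By \eqref{err1} and \eqref{err2},
$$\int\theta D\le\sigma j^6\int_{P'}|H|+\frac12\int\theta D+C\sum_{i\ge j}\eta_i^p .$$
By \eqref{poor} and H\"older's inequality, $\int_{P'}|H|\le\Lambda E_j^{1-1/r}$. Since $E_{j+1}\le\int\theta D$, we conclude that
$$E_{j+1}\le\Lambda E_j^{1+1/q-1/r}+Ce^{-cj^8}.\qedhere$$
\end{proof}

\begin{proof}[Proof of Theorem \ref{shield}]
Taking $\psi=w$ in Lemma \ref{error} gives
$$E_{j_0}\le\int_MD\le C\sum_{i\in\mathcal I}\eta_i^p\le Ce^{-cj_0^8}.$$
Since $p\ne2$, we have $\kappa>0$. So we can choose $j_0$ such that $E_{j_0}\le e^{-j_0^7}$ and, with the constants of Lemma \ref{decay},
$$e^{Cj^6-(1+\kappa)j^7}+Ce^{-cj^8}\le e^{-(j+1)^7}\qquad\text{for all }j\ge j_0 .$$
By induction,
\begin{equation}\label{final}
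E_j\le e^{-j^7}\qquad\text{for all }j\ge j_0 .
\end{equation}
Hence $D=0$ almost everywhere on $\{x<0\}$. There $\Psi=0$, so $u=w$ and $Xw=0$. Now \eqref{poinc} and the continuity of $u$ give (i).

Suppose that $u$ is constant in a neighborhood $N$ of a point of $\{x=0\}$. On $N\cap R_j$ we then have $D=\A(XB_j)\cdot XB_j\ge ce^{-pC_0j^6}$. For large $j$, the measure of $N\cap R_j$ is at least a fixed multiple of $j^{-6}$. This contradicts \eqref{final}, and (ii) follows.
\end{proof}

\begin{cor}\label{pair}
If a shield exists, then there are solutions $u,v$ on $M$ whose lifts are bounded and have properties {\rm (i)--(iii)} of Theorem \ref{main}.
\end{cor}

\begin{proof}
Let $f=\frac\delta2(x-\frac12)_+$, and let $u=u_0$ and $v=u_f$. Then $u-v+f\in W_0^{1,p}(M)$ and $(u-v)_+\le(u-v+f)_+$. So $u\le v$ by \eqref{lattice} and Lemma \ref{comp}. If $u\equiv v$, then $f\in W^{1,p}_0(M)$. This contradicts \eqref{poinc}, because $\partial_sf=0$. The other properties follow from Theorem \ref{shield}.
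\end{proof}

\section{$p$-harmonic functions on $\mathbb H^1\times\R$}

The shield on $\G$ will consist of translates and dilates of a single solution. This solution does not depend on $y$. Its key feature is Gaussian decay in $x$, combined with at most exponential decay in $s$.

\subsection{A Gaussian beam}

In this subsection $X=(\partial_x,x\partial_z,\partial_s)$, and constants depend only on $p$. We put
$$S=\{(x,z,s):0<z<\pi,\ s<0\},\qquad m=\min\{1,p-1\},\qquad\eps=\frac m{2p}.$$

\begin{prop}\label{beam}
There exists a solution $B$ on $\{s<0\}$, odd and $2\pi$-periodic in $z$, with the following properties:
\begin{enumerate}[label=\text{(\roman*)},font=\normalfont,leftmargin=*]
\item $|B|\le1$ and $XB\in L^p(S)$.
\item $|B|+|XB|\le Ce^{-\eps x^2/8}$ whenever $|x|\ge1$ and $s\le-1$.
\item $|XB|\ge ce^{Cs}$ whenever $1\le x\le2$ and $s\le-1$.
\end{enumerate}
\end{prop}

The construction starts from an explicit barrier.

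\begin{lem}\label{barrier}
The function $F=e^{\eps s-\eps x^2/2}\sin z$ is a supersolution in $S$.
\end{lem}

\begin{proof}
Let $\xi=X\log F=(-\eps x,\,x\cot z,\,\eps)$. This vector never vanishes, and we set $\nu=\xi/|\xi|$. Then $\sum_iX_i(|XF|^{p-2}X_iF)=F^{p-1}|\xi|^{p-2}\,\Gamma$, where
$$\Gamma=(p-1)|\xi|^2+\sum_iX_i\xi_i+(p-2)\sum_{i,k}\nu_i\nu_kX_i\xi_k .$$
The only non-zero derivatives of $\xi$ are
$$X_1\xi_1=-\eps,\qquad X_1\xi_2=\cot z,\qquad X_2\xi_2=-x^2-\xi_2^2 .$$
We also have $\nu_1\nu_2\cot z=-\eps\nu_2^2$ and $|\xi|^2-\xi_2^2=\eps^2(1+x^2)$. The latter gives $\xi_2^2(1-\nu_2^2)=\eps^2(1+x^2)\nu_2^2$. Substituting these identities, we obtain
\begin{align*}
\Gamma={}&\eps^2(1+x^2)\big(p-1+(p-2)\nu_2^2\big)\\
&-\eps\big(1+(p-2)(\nu_1^2+\nu_2^2)\big)-x^2\big(1+(p-2)\nu_2^2\big).
\end{align*}
Hence $\Gamma\le2p\eps^2(1+x^2)-m(\eps+x^2)=m(\eps-1)x^2\le0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{beam}]
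{\em Step 1: Construction.} The inequality $\|f\|_{L^p}\le C\|Xf\|_{L^p}$ holds on $W_0^{1,p}(S)$. Indeed, for $|x|\ge1$ one integrates in $z$, and the remaining part is then reached by integrating in $x$. Since $F\in W^{1,p}(S)$, there is a solution $B$ in $S$ with $B-F\in W_0^{1,p}(S)$. By \eqref{lattice} and Lemmas \ref{comp} and \ref{barrier},
\begin{equation}\label{BF}
0\le B\le F\quad\text{in }S .
\end{equation}

We extend $B$ to an odd $2\pi$-periodic function of $z$. The extension is locally in $W^{1,p}$, because $F$ is odd and periodic and $B-F\in W_0^{1,p}(S)$. If $\psi$ is a periodic test function, then the integral of $\A(XB)\cdot X\psi$ over a period equals
$$\int_S\A(XB)\cdot X\tilde\psi,\qquad\tilde\psi(x,z,s)=\psi(x,z,s)-\psi(x,-z,s).$$
This is zero, since $\tilde\psi$ vanishes for $z\in\{0,\pi\}$ and so belongs to $W_0^{1,p}(S)$. Thus $B$ is a solution on $\{s<0\}$, and (i) holds.

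\smallskip
{\em Step 2: Upper bounds.} Let $|x_0|\ge1$ and $s_0\le-1$. The function
$$(x,z,s)\mapsto B(x_0+x,\,z_0+x_0z,\,s_0+s)$$
satisfies the hypotheses of Proposition \ref{C1a} with $\beta=1/x_0$. By \eqref{BF} it is bounded by $e^{-\eps x_0^2/8}$ on $(-\frac12,\frac12)^3$. This proves (ii). It also shows that $\partial_zB$ is uniformly $\alpha$-H\"older continuous on $\{1\le x\le2,\ s\le-1\}$.

\smallskip
{\em Step 3: Monotonicity in $s$.} For $t>0$ the function $B^t(x,z,s)=e^{\eps t}B(x,z,s-t)$ is a solution in $S$, and $B^t\le F$ by \eqref{BF}. Hence $(B^t-B)_+\le F-B$. By \eqref{lattice} and Lemma \ref{comp} we get $B^t\le B$. In other words, $e^{-\eps s}B$ is non-decreasing in $s$, and so
\begin{equation}\label{mono}
\partial_sB\ge\eps B\quad\text{in }S\cap\{x>0\}.
\end{equation}

\smallskip
{\em Step 4: A lower bound for $B$.} The trace of $B$ on $\{s=0\}$ is that of $F$, so $B\not\equiv0$ on $S\cap\{x>0\}$. By the Harnack inequality, $B>0$ there. For $s_0\le-1$ consider the box
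$$K(s_0)=[\tfrac34,\tfrac94]\times[\tfrac14,\pi-\tfrac14]\times[s_0-1,s_0+\tfrac14].$$
The Harnack inequality holds on $K(s_0)$ with a constant independent of $s_0$. Chaining these boxes gives $B\ge ce^{Cs_0}$ on $K(s_0)$.

Near $z=0$ we use Hopf's barrier. Let $x_0\in[1,2]$, let $\varrho$ be the Euclidean distance to $(x_0,\frac12,s_0)$, and put $b=e^{-L\varrho^2}-e^{-L/4}$. On the annulus $\{\frac14<\varrho<\frac12\}\subset S$ we have $x\ge\frac12$, so $|X\varrho^2|\ge\frac14$. With $\nu=Xb/|Xb|$, it follows that
$$\sum_{i,k}\big(\delta_{ik}+(p-2)\nu_i\nu_k\big)X_iX_kb\ge e^{-L\varrho^2}(cL^2-CL)>0$$
for a sufficiently large constant $L$. So $b$ is a subsolution in the annulus. It vanishes on the outer sphere, and the inner sphere lies in $K(s_0)$. Lemma \ref{comp} gives $B\ge ce^{Cs_0}b$ in the annulus. In particular, $B(x_0,z,s_0)\ge ce^{Cs_0}z$ for $0\le z\le\frac14$. The same argument works near $z=\pi$. Thus, with $n(s)=ce^{Cs}\le1$,
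\begin{equation}\label{lower}
B\ge n(s)\sin z\qquad\text{for }1\le x\le2,\quad0\le z\le\pi,\quad s\le-1 .
\end{equation}

\smallskip
{\em Step 5: A lower bound for $XB$.} Let $1\le x\le2$ and $s\le-1$. By symmetry we may assume that $0\le z\le\pi$. By \eqref{lower}, $|\partial_zB|\ge n(s)$ for $z\in\{0,\pi\}$. By Step 2, $|\partial_zB|\ge n(s)/2$ whenever $z$ is within distance $c\,n(s)^{1/\alpha}$ of $\{0,\pi\}$. For all other $z$, \eqref{mono} and \eqref{lower} give $\partial_sB\ge c\,n(s)^{1+1/\alpha}$. Since $|XB|\ge\max\{|\partial_zB|,|\partial_sB|\}$, property (iii) follows.
\end{proof}

\subsection{Proof of Theorem \ref{main} and Corollary \ref{groups}}

\begin{proof}[Proof of Theorem \ref{main}]
Regard $B$ as a $p$-harmonic function on $\{s<0\}\subset\G$ that does not depend on $y$. Let $T_j$ be the left translation by $(-x_j,0,0,-2)$ followed by the group dilation with factor $j^6$. Define
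$$B_j=e^{-j^6}B\circ T_j=e^{-j^6}B\big(j^6(x-x_j),\ j^{12}z-j^{11}y,\ j^6(s-2)\big).$$
This function is $p$-harmonic for $s<2$ and $2\pi$-periodic in $y$ and $z$. So it is a solution on $M$, and $XB_j=j^6e^{-j^6}(XB)\circ T_j$. On $M$, the last argument of $B$ lies between $-3j^6$ and $-j^6$.

We check the three conditions of Definition \ref{defshield} for large $j$. Condition (i) follows from Proposition \ref{beam}(i) and a change of variables. On $R_j$ the first argument of $B$ lies in $[1,2]$. So parts (ii) and (iii) of Proposition \ref{beam} give $e^{-Cj^6}\le|XB_j|\le1$ there. On $Z_j$ the first argument has absolute value at least $j^4/12$. So part (ii) gives $|B_j|+|XB_j|\le e^{-cj^8}$ there.

Hence $(B_j)$ is a shield, and the theorem follows from Corollary \ref{pair}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{groups}]
Choose an orthonormal basis $e_1,\dots,e_k$ of $\mathfrak g_1$ such that $e_3,\dots,e_k$ span the kernel of $\mu([\cdot,\cdot])$. Normalize $\mu$ so that $\mu([e_1,e_2])=1$. Send $e_i$ to $X_i$ for $i\le3$, send $Z\in\mathfrak g_2$ to $\mu(Z)\partial_z$, and send the other $e_i$ and the higher layers to zero. This defines a surjective Lie algebra homomorphism, and hence a surjective homomorphism $\pi\colon G\to\G$.

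Let $u,v$ be as in Theorem \ref{main}. The horizontal gradient of $u\circ\pi$ is $((Xu)\circ\pi,0,\dots,0)$. Integrating test functions over the cosets of $\ker\pi$ shows that $u\circ\pi$ is $p$-harmonic in the region $\Om'=\pi^{-1}(\Om)$. The same is true of $v\circ\pi$.

Let $h$ be either $u\circ\pi$ or $(v-u)\circ\pi$. The interior of $\{h=0\}$ is non-empty and is not all of $\Om'$, so it has a boundary point $g_0\in\Om'$. In every neighborhood of $g_0$, the function $h$ vanishes on some open set but does not vanish identically. Any bounded region can be mapped onto a neighborhood of $g_0$ in $\Om'$ by left translations and a dilation. These maps preserve $p$-harmonicity, so the corollary follows.
\end{proof}

\section{Proof of Theorem \ref{euclid}}

Here we are free to choose the coefficients. We therefore construct a function together with a divergence-free flux, and read off $A$ at the end. We use coordinates $(x,y,s)$ on $\R^3$ and identify $1$-forms with vector fields. Note that $\nabla\phi\cdot\curl\tau$ is the density of $d\phi\wedge d\tau$. Constants depend only on $p$.

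\begin{lem}\label{cascade}
There exist $\ell,a_0,\alpha_0>0$, a Lipschitz function $\phi$ and a Lipschitz $1$-form $\tau$ on $\{x\ge0\}$, and a function $\gamma\colon[0,2\ell)\to(0,1]$ with the following properties:
\begin{enumerate}[label=\text{(\roman*)},font=\normalfont,leftmargin=*]
\item $\phi$ and $\tau$ are $2\pi$-periodic in $y$ and $s$, and vanish for $x\ge2\ell$.
\item At $x=0$ we have $\phi=a_0\cos y$ and $\tau=-\alpha_0\sin y\,ds$.
\item Almost everywhere on $\{0<x<2\ell\}$, with $\gamma=\gamma(x)$,
$$|\phi|+|\nabla\phi|\le C\gamma,\qquad|\tau|+|\curl\tau|\le C\gamma^{p-1},\qquad\nabla\phi\cdot\curl\tau\ge c\gamma^p .$$
\end{enumerate}
\end{lem}

\begin{proof}
{\em Step 1: Doubling the frequency.} For functions $a,b,\alpha,\beta$ of $x$, consider
\begin{equation}\label{ansatz}
\phi=a\cos y+b\cos2s,\qquad\tau=-\alpha\sin y\,ds+\tfrac12\beta\sin2s\,dy .
\end{equation}
Then $\curl\tau=(-\alpha\cos y-\beta\cos2s,\ \alpha'\sin y,\ \frac12\beta'\sin2s)$, and
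\begin{equation}\label{product}
\begin{aligned}
\nabla\phi\cdot\curl\tau={}&-(\alpha\cos y+\beta\cos2s)(a'\cos y+b'\cos2s)\\
&-\alpha'a\sin^2y-\beta'b\sin^22s .
\end{aligned}
\end{equation}
Let $\chi$ be smooth, with $\chi=1$ on $(-\infty,0]$ and $\chi=0$ on $[1,\infty)$. For a large constant $T$ and $|x|\le T+1$, put
$$a=e^{-2x}\chi(x-T),\qquad b=e^{-x}\chi(-x-T),\qquad\alpha=-a',\qquad\beta=-b'.$$
For $-T-1\le x\le-T$, the expression \eqref{product} equals $4e^{-4x}+O(e^{3T})$. For $T\le x\le T+1$ it equals $e^{-2x}+O(e^{-3T})$. We fix $T$ so large that both are positive. At $x=-T-1$ the pair $(\phi,\tau)$ has the form in (ii), with $a_0=e^{2T+2}$ and $\alpha_0=2a_0$.

For $|x|\le T$ we make the volume-preserving substitution $Y=y/2$, $Z=2s$. In the coordinates $(x,Y,Z)$ we have
$$\phi=e^{-2x}\cos2Y+e^{-x}\cos Z,\qquad\curl\tau=\nabla\phi .$$
So \eqref{product} is positive except at the critical points of $\phi$. These are the points with $e^{-x}=\frac12$ and $\cos2Y=-\cos Z=\pm1$. There are finitely many in each period, and at each of them the Hessian is $\Sigma=\pm\operatorname{diag}(\frac12,-1,\frac12)$.

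\smallskip
{\em Step 2: Removing the critical points.} Let $\omega$ be the coordinates $(x,Y,Z)$ centered at a critical point, and let $\xi=\Sigma\omega$. Since $\nabla\phi$ is divergence-free, the field
$$\tau_0(\omega)=\int_0^1t\,\nabla\phi(t\omega)\times\omega\,dt=\tfrac13\,\xi\times\omega+O(|\omega|^3)$$
satisfies $\curl\tau_0=\nabla\phi=\curl\tau$. On a small ball $\{|\omega|<r_0\}$, put $\lambda=r_0/|\omega|$ and replace $\phi$ and $\tau$ by
$$\tilde\phi=\phi(0)+\lambda(\phi-\phi(0)),\qquad\tilde\tau=\tau+(\lambda-1)\tau_0 .$$
These are Lipschitz and agree with $\phi$ and $\tau$ on the boundary of the ball. Write $\xi=\xi_r+\xi_t$, with $\xi_r$ parallel and $\xi_t$ orthogonal to $\omega$. Then
$$\nabla\tilde\phi=\lambda\big(\tfrac12\xi_r+\xi_t+O(|\omega|^2)\big),\qquad\curl\tilde\tau=\lambda\big(\xi_r+\tfrac23\xi_t+O(|\omega|^2)\big).$$
As $|\xi|\ge|\omega|/2$, we get $\nabla\tilde\phi\cdot\curl\tilde\tau\ge cr_0^2$ for small $r_0$. After making this change periodically at all critical points, we have $\nabla\phi\cdot\curl\tau\ge c$ almost everywhere on $\{|x|\le T+1\}$.

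\smallskip
{\em Step 3: Iteration.} Let $0<\rho<\frac12$, and define $\rho'$ by $4\rho'=(2\rho)^{p-1}$. For $T+1\le x\le T+2$ we use \eqref{ansatz} with $a=\alpha=0$. We let $b$ and $\beta$ be linear, starting from their common value $e^{-T-1}$ and ending at $\rho a_0$ and $4\rho'\alpha_0$, respectively. If $\rho$ is small, then both are strictly decreasing, and \eqref{product} is again bounded below by a positive constant.

Now translate in $x$ so that $(\phi,\tau)$ is defined for $0\le x\le\ell$, where $\ell=2T+3$. Consider the orientation-preserving similarity
$$\Theta(x,y,s)=(2(x-\ell),\,2s,\,-2y).$$
By our choice of end values, the identities
$$\phi=\rho\,\Theta^*\phi,\qquad\tau=\rho'\,\Theta^*\tau$$
hold at $x=\ell$. We use them to extend $\phi$ and $\tau$ continuously to $0\le x<2\ell$. Each application multiplies the sizes of $\phi$, $\nabla\phi$, $\tau$ and $\nabla\tau$ by $\rho$, $2\rho$, $2\rho'$ and $4\rho'$, respectively. It multiplies $\nabla\phi\cdot\curl\tau$ by $2\rho\cdot4\rho'=(2\rho)^p$. So (iii) holds with
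$$\gamma(x)=(2\rho)^k\quad\text{for}\quad2\ell(1-2^{-k})\le x<2\ell(1-2^{-k-1}),\quad k\ge0.$$
Since $2\rho<1$ and $4\rho'<1$, the extensions of $\phi$ and $\tau$ by zero to $x\ge2\ell$ are Lipschitz.
\end{proof}

\begin{lem}\label{ebeam}
There exist $\eps\in(0,1)$, a matrix field $A_0$ as in setting {\rm (E)} with $\det A_0=1$, and a solution $B$ of \eqref{Aeq} on $\R^3$ for $A=A_0$, with the following properties. The function $B$ is $2\pi$-periodic in $y$ and vanishes for $|x|\ge2\ell+2$. It satisfies $|B|+|\nabla B|\le Ce^{\eps s}$ almost everywhere, and $|\nabla B|\ge ce^{\eps s}$ for $|x|<2$.
\end{lem}

\begin{proof}
Translate $\phi$, $\tau$ and $\gamma$ so that they start at $x=2$. Let $\eps'=(p-1)\eps$, and for $x\ge2$ put
$$B=e^{\eps s}\phi,\qquad J=\curl(e^{\eps's}\tau).$$
By Lemma \ref{cascade}(iii), we can fix $\eps$ so small that for $2<x<2\ell+2$,
\begin{equation}\label{BJ}
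|B|+|\nabla B|\le C\gamma e^{\eps s},\qquad|J|\le C(\gamma e^{\eps s})^{p-1},\qquad J\cdot\nabla B\ge c(\gamma e^{\eps s})^p .
\end{equation}
For $x\le-2$ we define $B$, $J$ and $\gamma$ by reflection in $\{x=0\}$, so that the first component of $J$ is odd in $x$. For $|x|<2$ we put $\gamma=1$ and
$$B=a_0e^{\eps s}\cos y,\qquad J=e^{\eps's}\Big(-\frac{\alpha_0x}2\cos y,\ -\sin y,\ \frac{1+\alpha_0/2}{\eps'}\cos y\Big).$$
This field is divergence-free, and \eqref{BJ} holds here too. Both $B$ and the first component of $J$ are continuous across $\{x=\pm2\}$. So $B$ is locally Lipschitz and $\dv J=0$ in $\R^3$. Note that \eqref{BJ} implies $|\nabla B|\ge c\gamma e^{\eps s}$.

For $|x|\ge2\ell+2$ both $B$ and $J$ vanish, and we let $A_0=I$. Elsewhere put $\xi=\nabla B$ and $\zeta=(J\cdot\xi)^{2/p-1}J$. By \eqref{BJ} we have $|\zeta|\le C|\xi|$ and $\zeta\cdot\xi\ge c|\xi|^2$. Define
$$A_0=\frac{\zeta\otimes\zeta}{\zeta\cdot\xi}+\frac{|\xi|}{(\zeta\cdot\xi)^{1/2}}\Big(I-\frac{\xi\otimes\xi}{|\xi|^2}\Big).$$
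This matrix is symmetric, non-negative and bounded, and it has determinant $1$. Hence it is uniformly elliptic. Since $A_0\xi=\zeta$, we have $(A_0\xi\cdot\xi)^{(p-2)/2}A_0\xi=J$. Therefore $B$ is a solution.
\end{proof}

\begin{proof}[Proof of Theorem \ref{euclid}]
First let $n=3$. Put $T_j(x,y,s)=j^6(x-x_j,y,s)$, and consider only those $j\ge3$ for which $(2\ell+2)j^{-6}<h_j$. Define $A=A_0\circ T_j$ on $\{|x-x_j|<h_j\}$, and $A=I$ outside the union of these layers. This matrix field is as in setting (E), and $\det A=1$.

The function $B_j=e^{-2j^6}B\circ T_j$ is supported in $\{|x-x_j|<h_j\}$, so it is a solution on $M$ for the coefficients $A$. By Lemma \ref{ebeam},
$$|B_j|+|\nabla B_j|\le Cj^6e^{-j^6}\ \text{ on }M,\qquad|\nabla B_j|\ge ce^{-3j^6}\ \text{ on }R_j,$$
and $B_j$ vanishes near $Z_j$. Thus $(B_j)$ is a shield for large $j$, and Corollary \ref{pair} provides the required solutions.

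For $n>3$ we use the block diagonal matrix $A\oplus I_{n-3}$ and the same solutions, taken to be independent of the additional variables.
\end{proof}

\end{document}
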